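\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[round]{natbib}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{\textbf{Variance Reduction without Smoothness:\\ Stochastic Bregman Methods for Lipschitz Convex Sums}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimization of an average of $n$ convex functions that are Lipschitz, not smooth in any sense, and accessed only through subgradients. We show that variance reduction works in this setting. In dimension $d$, a stochastic Bregman method reaches relative accuracy $1/\kappa$ with $O(n\log\log\kappa+\kappa\sqrt{d\log(d\kappa)})$ subgradients, whereas stochastic mirror descent uses $O(\kappa^2)$ and cutting-plane methods use $\tilde O(nd)$. For $n\ge d$, the error attainable in polylogarithmically many passes thus drops from $1/\sqrt n$ to $\sqrt d/n$, and we prove that no randomized method does better, up to logarithmic factors. Among methods that choose their indices in advance, the complexity is $\tilde\Theta(\min\{\kappa^2,\,n+\sqrt d\,\kappa,\,nd\})$ in every regime. As an application, statistical preconditioning reaches the optimal statistical rate for nonsmooth losses with $O(\log\log N)$ rounds of communication, when $N$ samples are split over at most $\sqrt{N/(d\log N)}$ machines.
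\end{abstract}

\textbf{Keywords:} variance reduction, Bregman gradient, mirror descent, nonsmooth optimization, oracle complexity, statistical preconditioning.

\section{Introduction}
This paper concerns the convex problem
\begin{equation}\label{eq:problem}
\min_{x\in C}f(x),\qquad f(x)=\E_\xi[f_\xi(x)],
\end{equation}
where $C\subset\R^d$ is convex and compact. In the \emph{finite-sum} case, $\xi$ is uniform on $\{1,\dots,n\}$. An oracle returns a subgradient $\nabla f_\xi(x)$, according to a fixed measurable selection. We write $\nabla f(x)=\E[\nabla f_\xi(x)]$ and let $x^\star$ be a minimizer. Bregman divergences are defined with these selections:
\[
D_{f_\xi}(x,y)=f_\xi(x)-f_\xi(y)-\nabla f_\xi(y)^\top(x-y)\ \ge 0,\qquad D_f=\E[D_{f_\xi}].
\]
The stochastic Bregman gradient method, or stochastic mirror descent, iterates
\begin{equation}\label{eq:step}
x_{t+1}=\arg\min_{x\in C}\big\{\eta\, g_t^\top x+D_h(x,x_t)\big\},\qquad g_t=\nabla f_{\xi_t}(x_t),
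\end{equation}
for a reference function $h$. We work under its classical assumptions.

\begin{assumption}\label{ass}
The function $h:C\to\R$ is continuous and $1$-strongly convex for a norm $\|\cdot\|$, with $\min_Ch=h(x_0)=0$ and $\max_C h\le R^2/2$. Each $f_\xi$ is convex, and $\|\nabla f_\xi(x)\|_*\le G$ for all $x\in C$.
\end{assumption}

In particular $\|x-x_0\|\le R$ on $C$. Examples are $h=\frac12\|\cdot-x_0\|_2^2$, and the shifted entropy on the simplex with $R^2=2\log d$. For a target error $\eps$ we write $\kappa=GR/\eps$, and $\tilde O,\tilde\Theta$ hide logarithmic factors.

Iteration~\eqref{eq:step} reaches error $\eps$ in $O(\kappa^2)$ steps. For smooth finite sums, variance reduction replaces the dependence on $1/\eps^2$ by $n+1/\eps$, up to logarithms. \citet{DEH} investigated how far this extends beyond Euclidean smoothness. Their Bregman-SAGA analysis uses relative smoothness, an interior minimizer, and a gain function that compares the geometry at stored points with the geometry at the current one. This leaves a basic question: how much regularity does variance reduction need?

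With no smoothness, the usual mechanism fails. The difference $\nabla f_\xi(x)-\nabla f_\xi(\phi)$ can have norm of order $G$ however close $x$ and $\phi$ are to $x^\star$. The question nevertheless matters in at least two settings.

\medskip
\textbf{Sums with expensive subgradients.} In two-stage stochastic programming, Lagrangian decomposition and structured prediction, each $f_i$ is the value of an inner optimization problem. It is typically nonsmooth, and a subgradient costs one inner solve.

\medskip
\textbf{Distributed optimization.} Statistical preconditioning lets a server use its own data to save rounds of communication. Its usual analysis compares the Hessians of the local and global objectives, which is not possible for hinge, quantile or recourse losses.

\subsection*{Contributions and outline}
Our main result (Theorem~\ref{thm:vr}) is that Assumption~\ref{ass} is enough. A finite sum can be minimized to error $\eps$ with
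\begin{equation}\label{eq:main}
O\Big(n\log\log\kappa+\kappa\sqrt{d\log(d\kappa)}\Big)
\end{equation}
subgradients. Up to logarithms, this is the complexity of unaccelerated variance reduction for smooth functions with smoothness constant $\sqrt d\,G/R$. The best bound we know of in earlier work is $\tilde O(\min\{\kappa^2,nd\})$. For $n=d^2$ and $\kappa=d^{3/2}$, for instance, \eqref{eq:main} lowers it from $d^3$ to $\tilde O(d^2)$.

Two ideas are involved. The first is a Bregman method whose reference function gains curvature from past gradients and loses it again when the iterate moves away. Its regret is controlled by the \emph{absolute values} of the terms $g_t^\top(x_t-x^\star)$. The second is to over-weight the correction term of SVRG. These absolute values are then controlled by Bregman divergences of $f$, using convexity alone.

We also prove lower bounds. They show that~\eqref{eq:main} is optimal up to logarithms among all randomized methods for $\sqrt n\lesssim\kappa\lesssim n/\sqrt d$, and that this range of nearly linear complexity cannot be extended. For larger $\kappa$ they are tight for methods with non-adaptive indices.

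Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:sgd} analyzes the basic method, Section~\ref{sec:vr} treats variance reduction and its limits, and Section~\ref{sec:dist} gives the distributed application. The appendix begins with a table of rates.

\section{Related work}\label{sec:related}
Variance reduction was developed for smooth sums \citep{SVRG,SAGA,Mixed}, where \citet{Song} obtained a dependence on $n$ of the form $n\log\log n$. It has since been studied under weaker conditions: relative smoothness \citep{BBT,LFN} with further assumptions on $h$ \citep{DEH,Zhang}, and $(L_0,L_1)$-smoothness \citep{Everest}. The bounds for H\"older-continuous gradients of \citet{RJS} return to $\kappa^2$ at exponent zero. Our assumptions are not comparable with relative smoothness: we allow arbitrary kinks, but not unbounded gradients.

For nonsmooth sums, smoothing gives $\tilde O(n+\sqrt n\,\kappa)$ when a \emph{proximal} oracle is available for each $f_i$, and this is optimal in sufficiently high dimension \citep{AZH,WS}. With subgradients only, the general guarantees are $O(\kappa^2)$ \citep{NJLS} and $O(d\log\kappa)$ full passes for cutting planes \citep{NY}. \citet{Dong} improve on the latter when each $f_i$ depends on few coordinates. To our knowledge, no earlier subgradient method improves on both bounds for general Lipschitz convex sums.

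Several of our ingredients have precedents. Building curvature from past gradients, and the determinant argument that goes with it, come from the Online Newton Step \citep{HAK}. \citet{MetaGrad} use regret bounds in terms of $(g_t^\top(x_t-x^\star))^2$ to obtain fast rates. The case of Theorem~\ref{thm:regret} in which all these inner products are nonnegative is studied as contextual recommendation or online inverse optimization \citep{Gollapudi,Sakaue}, and we do not claim novelty for that case. Discarding cuts whose slack has grown appears in \citet{AV}, and paying for a change of model with negative regret appears in \citet{ZAK}. Our outer loop is a stochastic relative of DANE \citep{DANE}. Our lower bounds use the max function of \citet{NY} and chains of hidden directions, as in \citet{Nem94} and \citet{WS}.

In distributed optimization, few-round methods exist for smooth losses \citep{DANE,DSVRG,SPAG}. For nonsmooth losses, randomized smoothing uses $O(d^{1/4}\kappa)$ rounds \citep{Scaman}, highly parallel methods use $\tilde O(d^{1/3}\kappa^{2/3})$ \citep{Bubeck}, and cutting planes use $\tilde O(d)$.

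\section{Bregman Stochastic Gradient Descent with Forgetting}\label{sec:sgd}
\subsection{Preliminaries}
Algorithm~\ref{alg:inner} receives arbitrary vectors $g_t$ with $\|g_t\|_*\le\Gamma$. It has parameters $\lambda>0$ and $\gamma\in(0,1)$, and keeps a table $A$ of past gradients. When the iterates are interior and $h$ is differentiable, line 4 is the Bregman step~\eqref{eq:step} with $\eta=1$ and reference function $\lambda h+\frac\beta2\sum_{s\in A}\ell_s^2$.

\begin{algorithm}[ht]
\caption{Bregman-Forget$(h,\lambda,\gamma,\Gamma,T)$}\label{alg:inner}
\begin{algorithmic}[1]
\STATE $\beta=\gamma^2\lambda/(8\Gamma^2)$, \ $\Phi_1=\lambda h$, \ $x_1=\arg\min_C h$, \ $A=\emptyset$
\FOR{$t=1,\dots,T$}
\STATE Receive $g_t$, set $\ell_t(x)=g_t^\top(x-x_t)$ and add $t$ to $A$
\STATE $\Phi_t^+=\Phi_t+\ell_t+\frac\beta2\ell_t^2$, \quad $x_{t+1}=\arg\min_C\Phi_t^+$
\STATE \emph{Forget} every $s\in A$ with $\beta|\ell_s(x_{t+1})|\ge\gamma/2$: set $\theta_s=\beta\ell_s(x_{t+1})$, replace the term $\frac\beta2\ell_s^2$ by $\theta_s\ell_s$, and remove $s$ from $A$. Call the resulting function $\Phi_{t+1}$
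\ENDFOR
\end{algorithmic}
\end{algorithm}

For a table $A$, let $\|v\|_A^2=\lambda\|v\|^2+\beta\sum_{s\in A}(g_s^\top v)^2$. The following two lemmas are proved in Appendix~\ref{app:sgd}. The first says that forgetting leaves the iterate in place and raises the minimum.

\begin{lemma}[Forgetting]\label{lem:forget}
Let $\Phi$ be the sum of $\lambda h$, $\frac\beta2\sum_{s\in A}\ell_s^2$ and an affine function, and let $x$ minimize $\Phi$ on $C$. Then
\begin{equation}\label{eq:growth}
\Phi(y)\ge\Phi(x)+\tfrac12\|y-x\|_A^2\qquad\text{for all }y\in C.
\end{equation}
If $s\in A$ and $\frac\beta2\ell_s^2$ is replaced by $\theta\ell_s$ with $\theta=\beta\ell_s(x)$, then $x$ remains the minimizer and the minimum increases by $\theta^2/(2\beta)$.
\end{lemma}

Let $A_t$ be the table at line 4 of step $t$, and let $c_t=\min_C\Phi_t-\min_C\Phi_t^+$ be the \emph{cost} of that step. Each cost is small, and the indices present in the table at any one time have a small total cost.

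\begin{lemma}[Cost of a step]\label{lem:cost}
For every $t\le T$,
\[
\tfrac12\|x_{t+1}-x_t\|_{A_t}^2\le c_t\le\frac{\Gamma^2}{2\lambda},\qquad\text{and}\qquad\sum_{s\in A_t}c_s\le\frac d{2\beta}\log(1+T).
\]
\end{lemma}

\subsection{Convergence results}
\begin{theorem}\label{thm:regret}
Let $h$ be continuous and $1$-strongly convex with $\min_Ch=0$. For every sequence with $\|g_t\|_*\le\Gamma$ and every $z\in C$, the numbers $u_t=g_t^\top(x_t-z)$ satisfy
\begin{equation}\label{eq:regret}
\sum_{t=1}^T\big(u_t-\gamma|u_t|\big)\le\lambda h(z)+\frac{4\Gamma^2d\log(1+T)}{\gamma^2\lambda}.
\end{equation}
If $h\le R^2/2$, the \emph{tuned} value $\lambda=\Gamma\sqrt{8d\log(1+T)}/(\gamma R)$ makes the right-hand side at most $3\Gamma R\sqrt{d\log(1+T)}/\gamma$.
\end{theorem}

The Online Newton Step keeps all its curvature and pays $\beta u_t^2$ at each step. Bounding this by $\gamma|u_t|$ forces $\beta\lesssim\gamma/(\Gamma R)$, and gives the same inequality with $d\log T$ in place of $\sqrt{d\log T}$. Forgetting allows a larger $\beta$.

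\begin{proof}
Let $s\in A_t$. Then $\beta|\ell_s(x_t)|<\gamma/2$, either because $s$ was not forgotten at the previous step or because $s=t$. By Lemma~\ref{lem:cost},
\begin{equation}\label{eq:overshoot}
\beta^2\sum_{s\in A_t}\big(\ell_s(x_{t+1})-\ell_s(x_t)\big)^2\le\beta\|x_{t+1}-x_t\|_{A_t}^2\le\frac{\beta\Gamma^2}{\lambda}=\frac{\gamma^2}8 .
\end{equation}
Hence every index forgotten during the run has $\gamma/2\le|\theta_s|\le\gamma$. Let $S\subset A_T$ be the set of remaining indices. Forget them as well at the point $x_{T+1}$, which gives $|\theta_s|<\gamma/2$ for $s\in S$. The final function is
\[
\Phi=\lambda h+\sum_{t=1}^T(1+\theta_t)\ell_t,\qquad|\theta_t|\le\gamma .
\]
We now follow the minimum value. It starts at $0$ and decreases by $c_t$ at step $t$. By Lemma~\ref{lem:forget}, forgetting never decreases it, and forgetting an index $s\notin S$ increases it by at least $\gamma^2/(8\beta)=\Gamma^2/\lambda\ge c_s$. Only the costs of $S$ remain, so
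\[
\lambda h(z)-\sum_{t=1}^T(1+\theta_t)u_t=\Phi(z)\ge-\sum_{s\in S}c_s\ge-\frac d{2\beta}\log(1+T).
\]
Since $(1+\theta_t)u_t\ge u_t-\gamma|u_t|$, this proves~\eqref{eq:regret}. The last claim follows by substitution.
\end{proof}

With plain stochastic subgradients, we obtain a nonsmooth counterpart of the noise-at-the-optimum bounds of \citet{DEH}.

\begin{corollary}\label{cor:sgd}
Let $\sigma=\sup_{x\in C}\E[(f_\xi(x^\star)-f_\xi(x))_+]$. Under Assumption~\ref{ass}, run Algorithm~\ref{alg:inner} with $g_t=\nabla f_{\xi_t}(x_t)$, $\Gamma=G$, $\gamma\le1/2$ and tuned $\lambda$. The average $\bar x$ of $x_1,\dots,x_T$ satisfies
\[
\E f(\bar x)-f(x^\star)\le\frac{6GR\sqrt{d\log(1+T)}}{\gamma T}+4\gamma\sigma .
\]
\end{corollary}
\begin{proof}
Take $z=x^\star$ and $w_t=f_{\xi_t}(x_t)-f_{\xi_t}(x^\star)\le u_t$. The map $u\mapsto u-\gamma|u|$ is increasing, so $u_t-\gamma|u_t|\ge(1-\gamma)w_t-2\gamma(-w_t)_+$. Take expectations in~\eqref{eq:regret} and use the convexity of $f$.
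\end{proof}

\begin{remark}[Interpolation]
If $x^\star$ minimizes every $f_\xi$, then $\sigma=0$ and the rate is $\tilde O(GR\sqrt d/T)$. The next section obtains this rate without interpolation.
\end{remark}

\section{Variance reduction}\label{sec:vr}
Algorithm~\ref{alg:outer} works in epochs, like SVRG, but multiplies the correction term by a factor $\rho>1$. The estimator $g_t$ is therefore biased for $\nabla f(x_t)$. With $e_k=0$, it is an unbiased subgradient of $x\mapsto\nabla f(\phi)^\top x+\rho D_f(x,\phi)$. An epoch thus imitates one Bregman gradient step of size $1/\rho$ whose reference function is $f$ itself, and every convex function is $1$-smooth relative to itself.

\begin{algorithm}[ht]
\caption{Over-corrected Bregman-SVRG$((\gamma_k,\lambda_k,T_k)_{k\le K})$}\label{alg:outer}
\begin{algorithmic}[1]
\STATE $\phi_0=x_0$
\FOR{$k=1,\dots,K$}
\STATE Compute $\bar g=\nabla f(\phi_{k-1})+e_k$ with $\|\bar g\|_*\le G$ \quad (for a finite sum, $e_k=0$)
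\STATE $\rho=(1+\gamma_k)/(1-\gamma_k)$
\STATE Run Bregman-Forget$(h,\lambda_k,\gamma_k,4G,T_k)$ from scratch, with fresh samples $\xi_t$ and
\[ g_t=\bar g+\rho\big(\nabla f_{\xi_t}(x_t)-\nabla f_{\xi_t}(\phi_{k-1})\big) \]
\STATE Draw $\phi_k$ uniformly from $x_1,\dots,x_{T_k}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Convergence results}
Our potential is
\[
\psi(x)=\nabla f(x)^\top(x-x^\star)=\big[f(x)-f(x^\star)\big]+D_f(x^\star,x).
\]
Both terms are nonnegative, even if $x^\star$ lies on the boundary of $C$. The next lemma takes the place of the usual variance bound.

\begin{lemma}\label{lem:key}
Let $x,\phi\in C$, $\gamma\in(0,1)$, $\rho=\frac{1+\gamma}{1-\gamma}$ and $u=\big[\nabla f(\phi)+\rho(\nabla f_\xi(x)-\nabla f_\xi(\phi))\big]^\top(x-x^\star)$. Then
\[
\E_\xi\big[u-\gamma|u|\big]\ge(1-\gamma)\psi(x)-\frac{4\gamma}{1-\gamma}\psi(\phi).
\]
\end{lemma}
\begin{proof}
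Set $a_\xi=D_{f_\xi}(x,\phi)$, $b_\xi=D_{f_\xi}(x^\star,x)$ and $c_\xi=D_{f_\xi}(x^\star,\phi)$. Let $a,b,c$ be their expectations and $\Delta=f(x)-f(x^\star)$. Expanding the definitions gives
\[
(\nabla f_\xi(x)-\nabla f_\xi(\phi))^\top(x-x^\star)=a_\xi+b_\xi-c_\xi,\qquad\nabla f(\phi)^\top(x-x^\star)=\Delta-a+c .
\]
So $u=U-V$, where $U=\Delta+c+\rho(a_\xi+b_\xi)$ and $V=a+\rho c_\xi$ are nonnegative. It follows that $u-\gamma|u|\ge(1-\gamma)U-(1+\gamma)V$. Because $(1-\gamma)\rho=1+\gamma$, the terms in $a$ cancel in expectation:
\[
\E_\xi\big[u-\gamma|u|\big]\ge(1-\gamma)\Delta+(1+\gamma)b-\Big(\frac{(1+\gamma)^2}{1-\gamma}-(1-\gamma)\Big)c .
\]
The coefficient of $c$ is $4\gamma/(1-\gamma)$. Finally, $\Delta+b=\psi(x)$ and $c\le\psi(\phi)$.
\end{proof}

\begin{theorem}\label{thm:vr}
Let Assumption~\ref{ass} hold and $\kappa=GR/\eps\ge4$. Suitable parameters make Algorithm~\ref{alg:outer} return a point with $\E f(\phi_K)-f(x^\star)\le\eps$, using
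\[
K=O(\log\log\kappa)\ \text{ full subgradients and }\ \sum_{k}T_k=O\big(\kappa\sqrt{d\log(d\kappa)}\big)\ \text{ samples}.
\]
For a finite sum, the total number of oracle calls is given by~\eqref{eq:main}.
\end{theorem}

The number of full subgradients depends neither on $d$ nor on $n$. Each sample is queried at two points.

\begin{proof}
Consider an epoch with $\gamma_k\le1/5$. Then $\rho\le3/2$, so $\|g_t\|_*\le4G$ and Theorem~\ref{thm:regret} applies with $z=x^\star$. The error $e_k$ changes $u_t$ by at most $2R\|e_k\|_*$, and $u\mapsto u-\gamma_k|u|$ is $(1+\gamma_k)$-Lipschitz. Apply Lemma~\ref{lem:key} conditionally on the past at each step, sum over $t$, and divide by $(1-\gamma_k)T_k$. This gives
\begin{equation}\label{eq:epoch}
\E\psi(\phi_k)\le7\gamma_k\,\E\psi(\phi_{k-1})+3R\,\E\|e_k\|_*+\frac5{4T_k}\Big(\lambda_k\,h(x^\star)+\frac{64G^2d\log(1+T_k)}{\gamma_k^2\lambda_k}\Big).
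\end{equation}
With tuned $\lambda_k$, the last term is at most $15GR\sqrt{d\log(1+T_k)}/(\gamma_kT_k)$.

Fix targets $\eps_0\ge\eps_1\ge\dots\ge\eps_K$ with $\eps_0\ge GR\ge\psi(\phi_0)$. Take $\gamma_k=\eps_k/(14\eps_{k-1})$, let $T_k$ be the least positive integer satisfying the first condition below, and suppose that the second one holds:
\begin{equation}\label{eq:params}
\frac{T_k}{\sqrt{\log(1+T_k)}}\ge840\sqrt d\,GR\,\frac{\eps_{k-1}}{\eps_k^2},\qquad\E\|e_k\|_*\le\frac{\eps_k}{12R}.
\end{equation}
By induction, \eqref{eq:epoch} gives $\E\psi(\phi_k)\le\eps_k/2+\eps_k/4+\eps_k/4=\eps_k$.

Now choose $K=\lceil\log_{3/2}\log_2(2\kappa)\rceil$ and
\begin{equation}\label{eq:targets}
\eps_k=\tfrac\eps2\,2^{p_k},\qquad p_k=(3/2)^{K-k}.
\end{equation}
Then $\eps_0\ge GR$ and $\eps_K=\eps$. Moreover $\sum_k\eps_{k-1}/\eps_k^2=\frac2\eps\sum_k2^{-p_k/2}=O(1/\eps)$, which gives the bound on $\sum_kT_k$.
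\end{proof}

Relative strong convexity improves the rate in the same way.

\begin{corollary}\label{cor:strong}
Suppose in addition that $h$ is differentiable on $C$ and $D_f\ge\mu D_h$ with $\mu>0$. If $\kappa_\mu=G^2/(\mu\eps)\ge2$, a finite sum can be minimized to expected error $\eps$ with
\[
O\Big(n\log\kappa_\mu+\sqrt{d\,\kappa_\mu\log(d\kappa_\mu)}\Big)
\]
oracle calls.
\end{corollary}
\begin{proof}
In epoch $k$, replace $h$ by $D_h(\cdot,\phi_{k-1})$, whose value at $x^\star$ is at most $\psi(\phi_{k-1})/\mu$. The derivation of~\eqref{eq:epoch} applies conditionally on $\phi_{k-1}$. With $e_k=0$, $\gamma_k=1/56$ and $\lambda_k=\mu T_k/10$, it gives
\[
\E\psi(\phi_k)\le\tfrac14\E\psi(\phi_{k-1})+O\big(G^2d\log(1+T_k)/(\mu T_k^2)\big).
\]
Since $\frac\mu2\|x_0-x^\star\|^2\le\psi(x_0)\le G\|x_0-x^\star\|$, we have $\psi(x_0)\le2G^2/\mu$. A choice $T_k=O(\sqrt{d2^k\log(d2^k)})$ makes the last term at most $2^{-k}G^2/\mu$. Then $\E\psi(\phi_k)\le2^{1-k}G^2/\mu$ by induction, and we stop at $K=\lceil\log_2(2\kappa_\mu)\rceil$.
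\end{proof}

\subsection{Lower bounds}
Let $C$ be the Euclidean ball of radius $R$, and consider finite sums of convex functions that are $G$-Lipschitz for the Euclidean norm. A randomized method makes at most $N$ calls $(i,x)$ with $x\in C$, receives $f_i(x)$ and $\nabla f_i(x)$, and returns a point of $C$. Following \citet{AS}, we call its indices \emph{oblivious} if they are drawn independently of the instance. The query points may still be arbitrary. This covers SGD, SAGA, SVRG, random reshuffling, full-batch methods and Algorithm~\ref{alg:outer}. The proofs are in Appendix~\ref{app:vr}.

\begin{theorem}\label{thm:oblivious}
There is a universal $c>0$ with the following property. If $\kappa\ge8$ and a method has expected error at most $\eps$ on every instance, then $N\ge c\min\{n,\kappa^2\}$. If its indices are oblivious, then
\[
N\ge c\,\min\big\{\kappa^2,\ n+\sqrt d\,\kappa,\ nd\big\}.
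\]
\end{theorem}

The three terms are attained, up to logarithms, by stochastic mirror descent, Algorithm~\ref{alg:outer} and cutting planes. In particular, the term $\sqrt d\,\kappa$ cannot be accelerated with oblivious indices. The next result places no restriction on the indices.

\begin{theorem}\label{thm:adaptive}
Let $J,P$ be positive integers with $2JP\le n$ and $d\ge288JP^3\log(16nP^2)$. Every randomized method with $N<nP/8$ has, on some instance, expected error at least
\[
\frac{GR}{32\,n}\sqrt{\frac JP}.
\]
\end{theorem}

Let $n\ge d$, and take the largest $J$ allowed by the condition on $d$. Provided $J\ge1$, fewer than $P/8$ passes leave an error of order at least $GR\sqrt d/(nP^2\sqrt{\log n})$. By Theorem~\ref{thm:vr}, $O(\log\log n)$ passes give error $O(GR\sqrt{d\log n}/n)$. So the best error attainable in polylogarithmically many passes is $\tilde\Theta(GR\sqrt d/n)$, as soon as $d$ exceeds a corresponding power of $\log n$.

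\subsection{Remarks on implementation}
Each step of Algorithm~\ref{alg:inner} minimizes $\lambda h$ plus a convex quadratic over $C$. This costs more than a step of~\eqref{eq:step}, but involves no oracle call. The table may contain $T$ vectors, which can be avoided by forgetting in blocks.

\begin{proposition}\label{prop:blocks}
A variant of Algorithm~\ref{alg:inner} satisfies Theorem~\ref{thm:regret} while using $O(d^3\log(1+T)/\gamma^2)$ memory, and as many arithmetic operations per step in addition to the minimization in line 4.
\end{proposition}

With the targets $\eps_k=2^{-k}GR$ in~\eqref{eq:params}, we have $\gamma_k=1/28$. This overhead is then $\tilde O(d^3)$, the bound on $\sum_kT_k$ is unchanged, and $K=\lceil\log_2\kappa\rceil$.

\section{Statistically Preconditioned Distributed Optimization}\label{sec:dist}
Let the norm be Euclidean, and suppose that a server and several workers hold independent samples of $\xi$. In one round, the server broadcasts a point and receives an average of subgradients at that point. The server runs the inner loop of Algorithm~\ref{alg:outer} on its own samples.

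\begin{corollary}\label{cor:dist}
Let Assumption~\ref{ass} hold and $\kappa\ge4$. Problem~\eqref{eq:problem} can be solved to expected error $\eps$ in $O(\log\log\kappa)$ rounds, with $O(\kappa^2)$ samples over all workers and $O(\kappa\sqrt{d\log(d\kappa)})$ samples at the server.
\end{corollary}
\begin{proof}
Use the targets~\eqref{eq:targets}, and let $\bar g$ be the average of $N_k=\lceil(12GR/\eps_k)^2\rceil$ fresh subgradients at $\phi_{k-1}$. Then $\|\bar g\|_2\le G$ and $\E\|e_k\|_2\le G/\sqrt{N_k}$, so~\eqref{eq:params} holds. Finally, $\sum_kN_k=O(\kappa^2)$.
\end{proof}

Suppose that $N$ samples are split evenly over $M\le\sqrt{N/(d\log N)}$ machines, one of which acts as the server. Taking $\kappa$ to be a small multiple of $\sqrt N$ gives the minimax error $O(GR/\sqrt N)$ in $O(\log\log N)$ rounds. Each machine makes $O(N/M)$ oracle calls. No smoothness, strong convexity, margin or density condition is used.

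\section{Conclusion}
We have shown that (i) convexity and bounded subgradients suffice for variance reduction, with complexity $\tilde O(n+\sqrt d\,GR/\eps)$ for any strongly convex reference function, (ii) in the Euclidean case this gives the best accuracy attainable in polylogarithmically many passes, and (iii) statistical preconditioning extends to nonsmooth losses. Two questions remain open. For $P$ passes with adaptively chosen indices, our upper and lower bounds on the error differ by a factor of order $P$, up to logarithms. Our results also concern oracle calls and communication, and we do not know whether the same rate is possible with $\tilde O(d)$ arithmetic operations per step.

\appendix
\bigskip
\noindent Table~\ref{tab} collects the rates. Appendix~\ref{app:sgd} proves the lemmas of Section~\ref{sec:sgd}, and Appendix~\ref{app:vr} completes Section~\ref{sec:vr}.

\begin{table}[ht]
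\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}
\hline
Method or bound & Oracle & Number of calls\\ \hline
Stochastic mirror descent & subgradient & $\kappa^2$\\ \hline
Cutting planes & subgradient & $nd$\\ \hline
Smoothing and acceleration & proximal & $n+\sqrt n\,\kappa$\\ \hline
Algorithm~\ref{alg:outer} (Theorem~\ref{thm:vr}) & subgradient & $n+\sqrt d\,\kappa$\\ \hline
Lower bound, oblivious indices (Theorem~\ref{thm:oblivious}) & subgradient & $\min\{\kappa^2,\,n+\sqrt d\,\kappa,\,nd\}$\\ \hline
Lower bound, all methods (Theorem~\ref{thm:adaptive}) & subgradient & $(n\sqrt d\,\kappa)^{1/2}$\\ \hline
\end{tabular}
\caption{Euclidean complexity of Lipschitz convex sums, with $\kappa=GR/\eps$ and logarithms omitted. The last row is for $n\ge d$ and $n/\sqrt d\lesssim\kappa\lesssim nd^{1/6}$.}\label{tab}
\end{table}

\section{Missing proofs for Bregman SGD with forgetting (Section~\ref{sec:sgd})}\label{app:sgd}

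\begin{proof}[Proof of Lemma~\ref{lem:forget}]
For $\alpha\in(0,1)$, the minimality of $x$ and strong convexity give
\[
\Phi(x)\le\Phi(x+\alpha(y-x))\le(1-\alpha)\Phi(x)+\alpha\Phi(y)-\tfrac12\alpha(1-\alpha)\|y-x\|_A^2 .
\]
Subtracting $\Phi(x)$, dividing by $\alpha$ and letting $\alpha\to0$ proves~\eqref{eq:growth}. After the replacement, the function is
\begin{equation}\label{eq:replace}
y\mapsto\Phi(y)-\frac\beta2\big(g_s^\top(y-x)\big)^2+\frac{\theta^2}{2\beta}.
\end{equation}
By~\eqref{eq:growth}, it is at least $\Phi(x)+\theta^2/(2\beta)+\frac\lambda2\|y-x\|^2$, with equality at $y=x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
By Lemma~\ref{lem:forget}, $x_t$ minimizes $\Phi_t$. Since $\Phi_t^+(x_t)=\Phi_t(x_t)$, inequality~\eqref{eq:growth} for $\Phi_t^+$ gives the lower bound on $c_t$. The same inequality for $\Phi_t$ gives $\Phi_t^+(x_t+v)\ge\Phi_t(x_t)+g_t^\top v+\frac12\|v\|_{A_t}^2$ whenever $x_t+v\in C$. Hence
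\begin{equation}\label{eq:ct}
c_t\le\max_{v\in\R^d}\big\{-g_t^\top v-\tfrac12\|v\|_{A_t}^2\big\}\le\frac{\Gamma^2}{2\lambda}.
\end{equation}

By John's theorem, there is a matrix $Q\succ0$ with $v^\top Qv\le\|v\|^2\le d\,v^\top Qv$ for all $v$. In particular $g_s^\top Q^{-1}g_s\le d\,\Gamma^2$. Fix $t$, and for $s\in A_t$ let
\[
H_s=\lambda Q+\beta\sum_{r\in A_t,\ r\le s}g_rg_r^\top .
\]
A forgotten index never returns, so every $r$ in this sum belongs to $A_s$. Therefore $\|v\|_{A_s}^2\ge v^\top H_sv$, and~\eqref{eq:ct} yields
\[
c_s\le\tfrac12g_s^\top H_s^{-1}g_s\le-\frac1{2\beta}\log\big(1-\beta g_s^\top H_s^{-1}g_s\big)=\frac1{2\beta}\log\frac{\det H_s}{\det(H_s-\beta g_sg_s^\top)} .
\]
The sum over $s\in A_t$ telescopes. By the arithmetic-geometric mean inequality,
\[
\sum_{s\in A_t}c_s\le\frac1{2\beta}\log\frac{\det H_t}{\det(\lambda Q)}\le\frac d{2\beta}\log\Big(1+\frac{\beta T\Gamma^2}{\lambda}\Big)\le\frac d{2\beta}\log(1+T).\qedhere
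\]
\end{proof}

\section{Missing proofs for variance reduction (Section~\ref{sec:vr})}\label{app:vr}
In the two lower bounds we rescale so that $G=R=1$ and $\eps=1/\kappa$. It suffices to bound the expected error on a random instance.

\subsection{Proof of Theorem~\ref{thm:oblivious}}
\paragraph{Arbitrary indices.}
Let $r=\min\{n,\lfloor\kappa^2/64\rfloor\}$, and draw independent uniform signs $s_1,\dots,s_r$. Form $r$ disjoint groups of $b=\lfloor n/r\rfloor\ge n/(2r)$ indices. Set $f_i(x)=s_jx_1$ for $i$ in group $j$, and $f_i=0$ for the other indices. With $S=\sum_js_j$, the error of the output $\hat x$ is $\frac bn(|S|+S\hat x_1)$.

Let $Y$ be the sum of the signs seen by the method. It is a martingale with at most $N$ unit increments, so $\E[S\hat x_1]=\E[Y\hat x_1]\ge-\sqrt N$. Khintchine's inequality gives $\E|S|\ge\sqrt{r/2}$. If $N\le r/8$, the expected error is thus at least $1/\sqrt{32r}>\eps$. This proves $N\ge c\min\{n,\kappa^2\}$.

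\paragraph{Oblivious indices.}
Let $r=\min\{d,\lfloor\kappa^2/64\rfloor\}$ and $m=\lceil8n\sqrt r/\kappa\rceil\le n$. Draw uniform signs $s_1,\dots,s_r$ and, independently, a uniform subset $I$ of $m$ indices. Set
\[
q(x)=\max_{j\le r}\big(r^{-1/2}-s_jx_j\big),\qquad f_i=q\ \text{ for }i\in I,\qquad f_i=0\ \text{ otherwise}.
\]
Then $f=\frac mnq$ and $\min_Cf\le0$. At a query point $x$, order the coordinates $j\le r$ by decreasing $|x_j|$, breaking ties by index. The oracle returns the gradient of the first maximizing term in this order.

Whenever an index of $I$ is queried, reveal the still unknown signs in this order, until one satisfies $s_jx_j\le0$ or none is left. The revealed signs determine the answer, because the terms with unrevealed signs come later in the order and are no larger than term $j$. Each new sign stops the scan with probability at least $1/2$. So such a query reveals at most two new signs in conditional expectation.

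Since the indices are oblivious, the expected number of queries in $I$ is at most $Nm/n$. Suppose $Nm/n\le r/4$. By Markov's inequality, some sign is unrevealed at the end with probability at least $1/2$. The first such sign is conditionally uniform, and satisfies $s_j\hat x_j\le0$ with probability at least $1/2$. In that case $f(\hat x)\ge m/(n\sqrt r)\ge8\eps$. The expected error is then at least $2\eps$, a contradiction. Consequently
\[
N>\frac{rn}{4m}\ge\frac18\min\Big\{\frac{\sqrt r\,\kappa}8,\ nr\Big\}\ge c\min\{\kappa^2,\sqrt d\,\kappa,nd\}.
\]
Combining this with the first bound proves the theorem, after adjusting $c$.\qed

\subsection{Proof of Theorem~\ref{thm:adaptive}}
The instance consists of $J$ chains of length $P$. Each link is held by one hidden index, and looks like the zero function until the previous link has been found.

\paragraph{The instance.}
Put $\delta=1/(2\sqrt{JP})$, $\tau=\delta/(6P)$ and $\eta=2e^{-d\tau^2/2}$. The condition on $d$ gives $\eta\le1/(8nP^2)$. For $j\le J$ and $l\le P$, draw independent uniform vectors $v_{j,l}\in\{\pm d^{-1/2}\}^d$. Independently, draw distinct indices $i_{j,l}$ uniformly from $\{1,\dots,n\}$. With $a_{j,0}\equiv\delta$ and $a_{j,l}(x)=v_{j,l}^\top x$, set
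\[
f_{i_{j,l}}=\tfrac12\big(a_{j,l-1}-a_{j,l}-2\tau\big)_+ ,
\]
and let all other components be zero. The oracle returns the zero subgradient wherever a component vanishes. Each component is convex and $1$-Lipschitz. We have $f=\sum_jF_j$, where $F_j=\frac1n\sum_lf_{i_{j,l}}\ge0$, and telescoping gives
\begin{equation}\label{eq:telescope}
F_j(x)\ge\frac1{2n}\big(\delta-2P\tau-a_{j,P}(x)\big).
\end{equation}
By Hoeffding's inequality, $\mathbb P(|v_{j,l}^\top x|\ge\tau)\le\eta$ for every fixed $x\in C$.

\paragraph{The minimum is zero.}
Let $z=\delta\sum_{j,l}v_{j,l}$. Given $v_{j,l}$, the difference $a_{j,l}(z)-\delta$ is $\delta/d$ times a sum of $(JP-1)d$ independent signs. Its modulus is therefore at least $\tau$ with probability at most $2e^{-2d\tau^2}\le\eta$. Outside an event of probability $JP\eta$, all these differences have modulus less than $\tau$. Then $f(z)=0$ and $\|z\|_2^2=\delta\sum_{j,l}a_{j,l}(z)\le2JP\delta^2\le1$. Hence $\min_Cf=0$.

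\paragraph{One chain.}
Fix $j$, and condition on the other chains and on the randomness of the method. Consider a simulated run with a \emph{level} $l$, initially $0$. A query to $i_{j,l+1}$ raises the level by one and is answered truthfully. Queries to $i_{j,l'}$ with $l'\ge l+2$ receive value and subgradient zero. All other queries are answered truthfully.

At level $l$, the queries up to the next change of level are determined by $(i_{j,l'},v_{j,l'})_{l'\le l}$. Given these variables, $i_{j,l+1}$ is uniform on a set of at least $n/2$ indices. With conditional probability at least $1/2$, the first $\lfloor n/4\rfloor$ queries at this level miss it, and the level consumes at least $n/4$ queries. (To define all levels, continue the run after $N$ calls by cycling through the indices.) The number of such levels stochastically dominates a binomial variable with parameters $(P,1/2)$. So, with probability at least $1/2$, reaching level $P$ takes at least $nP/8>N$ queries.

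As long as the level is below $l'$, the simulated run does not depend on $v_{j,l'}$. Apply a union bound over the $N$ queries, the output and the $P$ vectors. Outside an event of probability $(N+1)P\eta$, each of these points $x$ satisfies $|v_{j,l'}^\top x|<\tau$ for all $l'$ above the current level. All simulated zeros are then correct, so the simulated and true runs coincide. If moreover level $P$ is not reached, \eqref{eq:telescope} gives
\[
F_j(\hat x)\ge\frac{\delta-3P\tau}{2n}=\frac\delta{4n}.
\]

\paragraph{Summing over chains.}
For each $j$, the events $F_j(\hat x)\ge\delta/(4n)$ and $\min_Cf=0$ hold together with probability at least
\[
\tfrac12-(N+1+J)P\eta\ \ge\ \tfrac12-2nP^2\eta\ \ge\ \tfrac14 .
\]
Therefore $\E[f(\hat x)-\min_Cf]\ge J\delta/(16n)=\sqrt{J/P}/(32n)$.\qed

\subsection{Proof of Proposition~\ref{prop:blocks}}
Append each new index to an open block. Close the block once its total cost reaches $\Gamma^2/(2\lambda)$, and open a new one whenever the current block is closed or forgotten. By Lemma~\ref{lem:cost}, every block has total cost at most $\Gamma^2/\lambda$. Replace line 5 by the following rule: forget all the indices of a block $B$ as soon as
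\[
\beta^2\sum_{s\in B}\ell_s(x_{t+1})^2\ge\gamma^2/4 .
\]
Lemmas~\ref{lem:forget} and~\ref{lem:cost} are unaffected. By~\eqref{eq:overshoot} and the triangle inequality, $\sum_{s\in B}\theta_s^2\le\gamma^2$, so $|\theta_s|\le\gamma$ still holds. Forgetting $B$ raises the minimum by at least $\gamma^2/(8\beta)=\Gamma^2/\lambda$, which pays for the whole block. The proof of Theorem~\ref{thm:regret} thus applies.

By Lemma~\ref{lem:cost}, the table contains at most $8d\log(1+T)/\gamma^2$ closed blocks. For each block we store only the quadratic polynomial $\sum_{s\in B}\ell_s^2$. It determines both the test above and, by~\eqref{eq:replace}, the effect of forgetting. Each block therefore needs $O(d^2)$ memory and $O(d^2)$ operations per step.\qed

\end{document}
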